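# The Selberg trace formula for arbitrary twists on hyperbolic manifolds with cusps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a non-compact hyperbolic manifold of finite volume in any dimension, or a non-compact cofinite hyperbolic orbisurface. For every finite-dimensional representation $\chi$ of its fundamental group, with no condition at the cusps, we construct meromorphic Eisenstein series and prove a spectral expansion and a trace formula. We also construct the Selberg zeta function and determine its divisor and functional equation. If the cusp monodromy is non-expanding, this function continues the Euler product. Otherwise the Euler product converges absolutely nowhere, but it is still the asymptotic expansion of the zeta function.

## 1. Introduction

### 1.1 Previous work

For unitary $\chi$ the theory is classical [V, H, GW]. For compact quotients and arbitrary $\chi$, the trace formula is due to Müller [Mü]; see also [DM1], and [Sp, FS] for zeta functions.

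With cusps, much less is known.

- Deitmar and Monheim [DM2] continued Eisenstein series on surfaces when $\chi$ is unitary at the cusps, as a first step towards a trace formula. Trace formulas under that hypothesis are treated in Monheim's thesis [Mo]; see the account in [FP1].
- Call $\chi$ *non-expanding* if $\chi(\gamma)$ has only eigenvalues of modulus one for every parabolic $\gamma$. For surfaces and such $\chi$, Fedosova and Pohl proved convergence of Eisenstein series [FP2] and of the Selberg Euler product [FP1]. They showed that for all other $\chi$ the product converges absolutely nowhere.
- They continued the product when a strict transfer operator approach exists (see [PW]), and left the interpretation of its zeros open. Fourier expansions for general monodromy are in [FPR].
- Deitmar [D] treats twisted cusp forms and lists the Eisenstein part of the spectral decomposition as open.
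- Pohl's survey of July 2026 [Po] describes a divisor formula for non-expanding twists as expected, and convergence in higher dimensions as work in progress. The recent divisor formula of [DP] is for unitary twists.

We solve these problems in finite volume, in every dimension, and remove the non-expanding hypothesis. We work with the Laplacian on $V$-valued functions. Other $K$-types and infinite volume are not treated.

### 1.2 Setting

Let $\mathbb H=\{(x,y):x\in\mathbb R^n,\ y>0\}$ with $n\ge1$. Let $\Gamma$ be a non-cocompact lattice of orientation-preserving isometries, torsion-free if $n\ge2$, and put $X=\Gamma\backslash\mathbb H$. Let $\chi:\Gamma\to GL(V)$ be **any** finite-dimensional complex representation. A *section* is a map $f:\mathbb H\to V$ with $f(\gamma z)=\chi(\gamma)f(z)$. With $\Delta$ the positive Laplacian, write
$$P=\Delta-\tfrac{n^2}4,\qquad s=\tfrac n2+\zeta,\qquad \mu=\zeta^2,\qquad \partial=\partial/\partial\mu,\qquad t=\log y .$$

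Fix upper half-space coordinates at each cusp $\mathfrak a$, of width one if $n=1$. Let $S$ be the disjoint union of the compact flat manifolds $S_{\mathfrak a}=\Gamma_{\mathfrak a}\backslash\mathbb R^n$. For large $Y$, $X$ is the union of a compact part $X_Y$ and $S\times[Y,\infty)$.

Let $Q=-\sum\partial_{x_i}^2$ act on sections over $S$. By Lemma 6, $L^2(S)=\bigoplus_{j\ge0}W_j$, where $d_j=\dim W_j$ is finite and $Q_j=Q|_{W_j}$ has a single eigenvalue $\kappa_j^2$. Here $W_0$ is the generalized kernel of $Q$, and we put $m=\dim W_0$. For $j\neq0$ choose $-\pi/2<\arg\kappa_j\le\pi/2$, and let $\sqrt{Q_j}$ be the corresponding matrix root.

For $n=1$, $W_0$ is the sum of the generalized $1$-eigenspaces of the cusp monodromies $\chi(\gamma_{\mathfrak a})$, and $Q_0=-(\log\chi(\gamma_{\mathfrak a}))^2$ on them.

In the cusps write $f=y^{n/2}\sum u_j$ with $u_j\in W_j$, and call $u_j$ the *modes* of $f$. The equation $(P+\zeta^2)f=0$ becomes $u_j''=(\zeta^2+e^{2t}Q_j)u_j$, where the prime is $d/dt$. It has the matrix solutions
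$$U_j(\zeta,y)=K_\zeta\big(y\sqrt{Q_j}\big)\quad(j\ne0),\qquad U_0(\zeta,y)=y^{-\zeta}\sum_{l\ge0}\frac{(y^2Q_0/4)^l}{l!\,(1-\zeta)_l}.$$
The last sum is finite. A section is *outgoing* if, for large $y$, every mode has the form $U_j(\zeta,y)v_j$.

Let $\mathcal P(\zeta_0)$ be the space of polar parts $F=\sum_{l\ge1}F_l(\zeta-\zeta_0)^{-l}$ (finite sums, with smooth sections $F_l$) such that

- $(P+\zeta^2)F$ has no pole, and
- each mode of $F$ is the polar part of $U_j(\zeta,y)v_j(\zeta)$ for a meromorphic germ $v_j$.

The *resonance multiplicity* is $\nu(\zeta_0)=\dim\mathcal P(\zeta_0)$. For $\zeta_0\ne0$, $F$ is determined by $\operatorname{Res}2\zeta F$, so $\nu(\zeta_0)$ counts outgoing generalized eigenfunctions.

### 1.3 Results

A primed sum gives weight $\frac12$ to points with $\operatorname{Re}\zeta=0$. An integral through a pole means the average of the two indented integrals.

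**Theorem 1 (Eisenstein series and spectral expansion).**

(a) *For $\zeta$ outside a discrete set and compactly supported $f$, the equation $(P+\zeta^2)F=f$ has a unique outgoing solution $R(\zeta)f$. For $v\in W_0$ there is a unique solution $E(\zeta,v)$ of $(P+\zeta^2)E=0$ whose non-zero modes are outgoing and whose zero mode has the form*
$$U_0(-\zeta,y)v+U_0(\zeta,y)\Phi(\zeta)v .$$
*The families $R,E,\Phi$ are meromorphic on $\mathbb C$, and*
$$\Phi(-\zeta)\Phi(\zeta)=1,\qquad E(\zeta,v)=E(-\zeta,\Phi(\zeta)v).$$

(b) *Let $E^\vee$ belong to the dual representation. Let $v_a$ be a basis of $W_0$ and $v_a^\vee$ the dual basis, all pairings being bilinear integrals. There are $N\in\mathbb N$ and $R_k\to\infty$ such that, with $w_\varepsilon(\zeta)=\exp(-\varepsilon(-\zeta^2)^N)$, every smooth compactly supported section satisfies, in $L^2_{\rm loc}$,*
$$f=\lim_{\varepsilon\downarrow0}\lim_{k\to\infty}\Big[\sideset{}{'}\sum_{\operatorname{Re}\zeta_0\ge0,\ |\zeta_0|<R_k}\operatorname{Res}_{\zeta_0}2\zeta w_\varepsilon R(\zeta)f+\frac1{4\pi}\int_{-R_k}^{R_k}w_\varepsilon(ir)\sum_a\big(f,E^\vee(-ir,v_a^\vee)\big)E(ir,v_a)\,dr\Big].$$

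(c) *Suppose $\chi$ is non-expanding and $v$ is supported at the cusp $\mathfrak a$. Put $e_v=y^{n/2}U_0(-\zeta,y)v$. For large $\operatorname{Re}\zeta$,*
$$E(\zeta,v)(z)=\sum_{\gamma\in\Gamma_{\mathfrak a}\backslash\Gamma}\chi(\gamma)^{-1}e_v(\gamma z).$$

For $v\in V^{\Gamma_{\mathfrak a}}$ we have $e_v=y^sv$, and (c) is the series of [DM2, FP2].

We need three pieces of geometric data. First, for hyperbolic $\gamma$ with length $\ell_\gamma$, primitive length $\ell_\gamma^0$ and holonomy $m_\gamma\in SO(n)$, put
$$c_\gamma=\frac{\ell^0_\gamma\operatorname{tr}\chi(\gamma)\,e^{-n\ell_\gamma/2}}{\det(1-e^{-\ell_\gamma}m_\gamma)}.$$
Second, put
$$\rho(r)=\frac{\dim V\operatorname{vol}X}{(4\pi)^{\frac{n+1}2}\Gamma(\frac{n+1}2)}\frac{\Gamma(\frac n2+ir)\Gamma(\frac n2-ir)}{\Gamma(ir)\Gamma(-ir)}+\sum_{[\gamma]\ \rm elliptic}\frac{\operatorname{tr}\chi(\gamma)}{4|\Gamma_\gamma|\sin\theta_\gamma}\frac{\cosh(\pi-2\theta_\gamma)r}{\cosh\pi r},$$
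where $2\theta_\gamma\in(0,2\pi)$ is the rotation angle and $\Gamma_\gamma$ the centralizer. Third, put
$$\delta_\chi=-\xi'(0),\qquad \xi(w)=\sum_{j\ne0}d_j\kappa_j^{-w},$$
using the continuation of $\xi$ given in §4.

For $n=1$, Lerch's formula gives $\delta_\chi=\sum\log(2\sin\pi\alpha)$. The sum runs over the eigenvalues $e^{2\pi i\alpha}\neq1$ of the cusp monodromies, with $\arg\alpha,\arg(1-\alpha)\in(-\frac\pi2,\frac\pi2]$.

For even $g\in C_c^\infty(\mathbb R)$ let $h(r)=\int g(t)e^{irt}dt$. With $\psi$ the digamma function, set
$$\mathcal G(g)=\int_{\mathbb R}h\rho\,dr+\sum_{[\gamma]\ \rm hyp}c_\gamma g(\ell_\gamma)-(\delta_\chi+m\log2)g(0)+\frac m2h(0)-\frac m{2\pi}\int_{\mathbb R}h(r)\psi(1+ir)\,dr .$$

**Theorem 2 (trace formula).** *Let $\varphi=\det\Phi$ and $h_\varepsilon(r)=h(r)e^{-\varepsilon r^2}$. For every $\chi$, $(\varphi'/\varphi)(ir)$ defines a tempered distribution, and*
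$$\lim_{\varepsilon\downarrow0}\Big[\sideset{}{'}\sum_{\operatorname{Re}\zeta\ge0}\nu(\zeta)h_\varepsilon(i\zeta)-\frac1{4\pi}\int_{\mathbb R}h_\varepsilon(r)\frac{\varphi'}{\varphi}(ir)\,dr\Big]=\mathcal G(g)+\sum_{k\ge1}\operatorname{rk}(Q_0^k)\,h(ik).$$
*The sum on the left converges absolutely. For non-expanding $\chi$ this remains true, and the formula holds, with $\varepsilon=0$.*

The last term comes from Jordan blocks and has no unitary analogue. The familiar term $\frac14h(0)\operatorname{tr}\Phi(0)$ is contained in the contribution of $\nu(0)$.

Let $e(X^\circ)$ be the Euler characteristic of $X$ with its cone points removed. For $k\ge0$ put
$$t_k=-e(X^\circ)\dim V\,\frac{(2k+n)(k+n-1)!}{k!\,n!}-\sum_{\text{cone points }z}\dim\big(V\otimes\operatorname{Sym}^{2k}\mathbb C^2\big)^{\Gamma_z}.$$

**Theorem 3 (zeta function).** *For every $\chi$ there is a unique meromorphic function $Z(s,\chi)$ of finite order that tends to $1$ as $s\to+\infty$ and has divisor*
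$$\sum_\zeta\nu(\zeta)\,[\tfrac n2+\zeta]+\sum_{k\ge0}t_k\,[-k]-m\sum_{k\ge0}[\tfrac n2-k]-\sum_{k\ge1}\operatorname{rk}(Q_0^k)\,[\tfrac n2+k].$$

(a) *It satisfies*
$$\frac{Z(\frac n2-\zeta,\chi)}{Z(\frac n2+\zeta,\chi)}=\varphi(\zeta)\,e^{-2\zeta(\delta_\chi+m\log2)}\Big(\frac{\Gamma(1-\zeta)}{\Gamma(1+\zeta)}\Big)^m\exp\Big(4\pi\int_0^\zeta\rho(iw)\,dw\Big).$$

(b) *For every $L>0$ and $\theta<\pi/2$ there is $N$ such that, as $\zeta\to\infty$ in $\Sigma_\theta=\{|\arg\zeta|\le\theta\}$,*
$$\log Z(s,\chi)=-\sum_{\ell_\gamma\le L}\frac{c_\gamma}{\ell_\gamma}e^{-\zeta\ell_\gamma}+O\big(|\zeta|^Ne^{-L\operatorname{Re}\zeta}\big).$$

(c) *If $\chi$ is non-expanding, then for large $\operatorname{Re}s$,*
$$Z(s,\chi)=\prod_{[\gamma]\ \rm prim.\ hyp.}\ \prod_{k\ge0}\det\big(1-\chi(\gamma)\otimes\operatorname{Sym}^k(m_\gamma)\,e^{-(s+k)\ell_\gamma}\big).$$

**Corollary 4.** *Suppose $Q$ has no eigenvalue in $(-\infty,0]$. For $n=1$ this says that no cusp monodromy has a positive real eigenvalue. Then the $L^2$-eigenvalues $r_j^2$ of $P$ are discrete, with finite algebraic multiplicities, and*
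$$\lim_{\varepsilon\downarrow0}\sum_jh(r_j)e^{-\varepsilon r_j^2}=\int h\rho\,dr+\sum c_\gamma g(\ell_\gamma)-\delta_\chi g(0),$$
$$\#\{j:|r_j|\le R\}\sim\frac{\dim V\operatorname{vol}X}{(4\pi)^{\frac{n+1}2}\Gamma(\frac{n+3}2)}R^{n+1}.$$

**Corollary 5.** *For every non-expanding $\chi$, in every dimension, the Ruelle zeta function extends meromorphically to $\mathbb C$. If $\mathrm{St}$ is the standard representation of $SO(n+1,1)$, then*
$$\prod_{[\gamma]\ \rm prim.\ hyp.}\det\big(1-\chi(\gamma)e^{-s\ell_\gamma}\big)=\prod_{b,c\ge0,\ b+c\le n}Z\big(s+2b+c,\ \chi\otimes\wedge^c\mathrm{St}\big)^{(-1)^c(n+1-b-c)} .$$

Earlier results on cusped manifolds of higher dimension concern unitary twists [GP] and representations of the ambient group [Pf].

**Method.** For expanding $\chi$, the sums over $\Gamma$ that usually define the resolvent and the Eisenstein series diverge. We instead cut off finitely many modes, as in the pseudo-Laplacian of Lax–Phillips and Colin de Verdière [CdV], and restore them through a finite Bessel determinant. This gives a function $D(\zeta)$ that detects the resonances. We then compute the asymptotics of $D$ to every exponential order, using only locally finite sums over $\Gamma$. These asymptotics imply the trace formula.

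## 2. The cusp modes

**Lemma 6.** *There is a Hermitian bundle metric over $S$ for which the decomposition $\bigoplus W_j$ is orthogonal. There are numbers $a_j\ge1$ such that*
$$\|Q_j-a_j^2\|=O(a_j),\qquad \kappa_j=a_j+O(1),\qquad d_j=O(1),\qquad\#\{j:a_j\le R\}=O(R^n),$$
*and $\|f\|^2_{H^l}\asymp\sum a_j^{2l}|f_j|^2$.*

*Proof.* Let $\mathsf L$ be the translation lattice of $\Gamma_{\mathfrak a}$. Choose commuting matrices $A=(A_1,\dots,A_n)$ with $\chi(l)=e^{il\cdot A}$ on $\mathsf L$, whose distinct joint eigenvalues $\alpha$ are incongruent modulo $2\pi\mathsf L^*$.

A section on $\mathsf L\backslash\mathbb R^n$ is $e^{ix\cdot A}$ times a periodic function. Fourier expansion decomposes the sections into spaces $W_\omega$, $\omega\in\alpha+2\pi\mathsf L^*$, consisting of the sections $e^{i\omega\cdot x}\times$ polynomial. On $W_\omega$, $Q$ acts as $(\omega+A-\alpha)\cdot(\omega+A-\alpha)$.

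Declare the generalized eigenspaces of $A$ orthogonal. Then the $W_\omega$ are orthogonal for the metric $|e^{-ix\cdot A}f(x)|$. The finite group $\Gamma_{\mathfrak a}/\mathsf L$ permutes them by rotating $\omega$, so they remain orthogonal for the averaged metric.

Let $W_j$ be the space of invariants in the sum over an orbit, and let $a_j=1+|\operatorname{Re}\omega|$. Merge the finitely many spaces with $\omega\cdot\omega=0$ into $W_0$, with $a_0=1$. The estimates follow because $\operatorname{Im}\omega$ is bounded. ∎

Extend this metric to $X$, independently of $y$ in the cusps. It defines our $L^2$ spaces.

Put
$$\Lambda(u)=-uK_\zeta'(u)/K_\zeta(u),\qquad G^0(t,t';u)=I_\zeta(ue^{\min(t,t')})K_\zeta(ue^{\max(t,t')}).$$
Then $G^0$ is a Green function for $-d^2/dt^2+u^2e^{2t}+\mu$.

If $v,w$ solve the homogeneous equation, then $(w\,\partial v'-w'\partial v)'=wv$. Take $v=K_\zeta(ue^t)$, and take $w=v$ or $w=I_\zeta(ue^t)$. The boundary terms at $+\infty$ vanish. Using the Wronskian $u(KI'-IK')=1$ we obtain
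$$\int_0^\infty\frac{K_\zeta(ue^t)^2}{K_\zeta(u)^2}dt=\partial\Lambda(u)\qquad(\operatorname{Re}u>0),\tag{1}$$
$$\Psi^0(u):=\int_u^{u+\infty}I_\zeta(x)K_\zeta(x)\frac{dx}x=\partial\log K_\zeta(u)+I_\zeta(u)K_\zeta(u)\,\partial\Lambda(u).\tag{2}$$

**Lemma 7.** *Fix $\theta<\pi/2$ and $\Omega=\{|u|\ge c,\ |\arg u|\le2\pi/3,\ |\operatorname{Im}u|\le C\}$. For large $\zeta\in\Sigma_\theta$, uniformly for $u\in\Omega$ and bounded $t,t'$,*
$$K_\zeta(u)\ne0,\qquad \partial\Lambda(u)=O(1),\qquad G^0(t,t';u)=O(1).$$
*For bounded $u\in\Omega$ we also have $\Lambda(u)=\zeta+O(1)$.*

*Proof.* For bounded $u$, apply Cauchy's estimates to
$$I_\zeta(u)=\frac{(u/2)^\zeta}{\Gamma(1+\zeta)}\big(1+O(\zeta^{-1})\big),\qquad K_\zeta(u)=\tfrac12\Gamma(\zeta)(u/2)^{-\zeta}\big(1+O(\zeta^{-1})\big).$$
These standard formulas hold in every $\Sigma_\theta$. They follow from the power series of $I_{\pm\zeta}$, Stirling's formula and, near the integers, the maximum principle.

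For large $u\in\Omega$, $\arg u$ is small. Multiplying by $\bar\zeta/|\zeta|$ and taking real parts shows that the form $\mathfrak q(v,w)=\int v'\bar w'+(u^2e^{2t}+\zeta^2)v\bar w$ satisfies
$$|\mathfrak q(v,v)|\asymp\mathfrak n(v):=\int|v'|^2+(|u|^2e^{2t}+|\zeta|^2)|v|^2 .$$
On the line take $v=G^0(\cdot,t';u)$. Then $\sup|v|^2\le\mathfrak n(v)\ll|v(t')|$, so $G^0=O(1)$.

On $[0,\infty)$ take $v=K_\zeta(ue^t)$. Then $\mathfrak q(v,w)=-v'(0)\overline{w(0)}$, so $v(0)\ne0$. Normalize $v(0)=1$ and let $w$ be a fixed cutoff with $w(0)=1$. From $\mathfrak q(v,v)=\mathfrak q(v,w)$ we get $\mathfrak n(v)\ll\mathfrak n(w)\ll|u|^2+|\zeta|^2$. Now (1) gives $\partial\Lambda=O(1)$. ∎

For $j\ne0$ let $G_j^0=G^0(\cdot,\cdot;\sqrt{Q_j})$. For the zero mode put
$$G_0^0(t,t')=(2\zeta)^{-1}U_0(-\zeta,e^{\min(t,t')})\,U_0(\zeta,e^{\max(t,t')}).$$
The analogous bounds hold for this mode, since $U_0(\pm\zeta,y)=y^{\mp\zeta}(1+O(\zeta^{-1}))$ for bounded $t$.

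## 3. The spectral determinant

### 3.1 Construction

Fix $\theta<\pi/2$, a large $Y=e^T$, and a finite set $J\ni0$ of *low* modes. The other modes are *high*. Put
$$W=\bigoplus_{j\in J}W_j,\qquad\mathcal H=L^2(X_Y)\oplus\bigoplus_{j\notin J}L^2([T,\infty),W_j).$$
Let $\mathcal V\subset\mathcal H$ consist of the elements whose high modes are continuous across $t=T$ and for which
$$\mathfrak e(f)=\int_{X_Y}|\nabla f|^2+\sum_{j\notin J}\int_T^\infty\big(|u_j'|^2+e^{2t}a_j^2|u_j|^2\big)dt<\infty .$$
Let $\tau:\mathcal V\to W$ evaluate the low modes at $T$. With $\nabla^\dagger$ the metric adjoint of the flat connection and $u=\sum u_j$, define
$$\mathfrak b(f,\tilde f)=\int_{X_Y}\Big(\langle\nabla f,\nabla^\dagger\tilde f\rangle-\tfrac{n^2}4\langle f,\tilde f\rangle\Big)-\tfrac n2\langle u(T),\tilde u(T)\rangle+\sum_{j\notin J}\int_T^\infty\big(\langle u_j',\tilde u_j'\rangle+e^{2t}\langle Q_ju_j,\tilde u_j\rangle\big)dt.$$
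For smooth $f$, Green's formula gives
$$\mathfrak b(f,\tilde f)=\langle Pf,\tilde f\rangle_{\mathcal H}+\langle u'_{\rm low}(T),\tau\tilde f\rangle.\tag{3}$$

Choose $J$, depending only on $\theta$, so that $\|Q_j-a_j^2\|\le\frac18a_j^2\cos\theta$ for $j\notin J$. The remaining terms of $\mathfrak b-\mathfrak e$ are of lower order on $X_Y$. Hence
$$|\mathfrak b(f,f)-\mathfrak e(f)|\le\tfrac14\mathfrak e(f)\cos\theta+C_Y\|f\|^2.$$
Therefore $B=\mathfrak b+\mu:\mathcal V\to\mathcal V^*$ satisfies, for large $\zeta\in\Sigma_\theta$,
$$\operatorname{Re}\frac{\bar\zeta}{|\zeta|}\langle Bf,f\rangle\ge\frac{\cos\theta}2\big(\mathfrak e(f)+|\zeta|^2\|f\|^2\big).\tag{4}$$

The form $\mathfrak e$ has $O(\lambda^{(n+2)/2})$ eigenvalues below $\lambda$. Indeed, Neumann bracketing reduces this to Weyl's bound on $X_Y$ and to $O(\lambda^{n/2})$ modes, each contributing $O(\sqrt\lambda\log\lambda)$.

So $B^{-1}$ is meromorphic in $\mu$, and on $\mathcal H$ it lies in the Schatten class of index $q=n+2$. Fix a large $\mu_0$ and put
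$$D_0(\mu)={\det}_q\big(1+(\mu-\mu_0)B(\mu_0)^{-1}\big),\qquad M(\mu)=\tau B^{-1}\tau^* .$$
For any $K$ in this Schatten class, both $|\det_q(1+K)|$ and $\|\det_q(1+K)(1+K)^{-1}\|$ are at most $\exp C(1+\|K\|_q^q)$ [DS, §XI.9]. By the resolvent identity, $D_0$ and $D_0B^{-1}:\mathcal V^*\to\mathcal V$ are entire of order at most $2q$ in $\zeta$.

Let $U,U'\in\operatorname{End}W$ be the values at $T$ of $\bigoplus_{j\in J}U_j$ and of its $t$-derivative. Define
$$\mathbf M(\zeta)=U-MU',\qquad D(\zeta)=D_0(\zeta^2)\det\mathbf M(\zeta).$$
Then $D$ is meromorphic of order at most $2q$.

### 3.2 Proof of Theorem 1(a)

A high mode solving the homogeneous equation is square integrable exactly when it is outgoing. Indeed, its $I_\zeta$-coefficient is its Wronskian with the exponentially decaying $K_\zeta$.

If all high modes of a solution are outgoing, their total energy is finite. For large $j$, integration by parts bounds the energy of $u_j$ by $C|u_j(T)||u_j'(T)|$, which is summable. Both statements also hold for polar parts, by induction on the coefficients, because $I_\zeta,K_\zeta$ form a fundamental system entire in $\zeta$.

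By (3), for $f_0$ supported in $X_Y$, outgoing solutions of $(P+\mu)F=f_0$ therefore correspond to pairs $(f,v)\in\mathcal V\oplus W$ with
$$\mathbf B(\zeta)\binom fv=\binom{f_0}0,\qquad \mathbf B=\begin{pmatrix}B&-\tau^*U'\\-\tau&U\end{pmatrix}.\tag{5}$$
Here $F$ is obtained from $f$ by attaching the low modes $U_j(\zeta,y)v_j$ above $Y$. This also makes sense for compactly supported $f_0\in H^{-1}$.

For large $\zeta\in\Sigma_\theta$, Lemma 7 shows that $U$ is invertible and that $\Lambda:=-U'U^{-1}=\zeta+O(1)$. Eliminating $v$ turns (5) into $(B+\tau^*\Lambda\tau)f=f_0$. This operator still satisfies (4). So $\mathbf B$ is invertible there, and
$$\|R(\zeta)\|_{L^2(X_Y)\to L^2(X_Y)}=O(|\zeta|^{-2})\qquad(\zeta\to\infty\text{ in }\Sigma_\theta).\tag{6}$$

Eliminating $f$ instead gives $v=\mathbf M^{-1}\tau B^{-1}f_0$ and $f=B^{-1}(f_0+\tau^*U'v)$. Thus $R$ is meromorphic on $\mathbb C$, of order at most $2q$ on each $X_Y$. By uniqueness of outgoing solutions it is independent of $\theta,J,Y$.

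Similarly, a homogeneous solution with low modes $U_0(-\zeta,y)v+U(\zeta,y)w$ and outgoing high modes exists exactly when $\mathbf M(-\zeta)v+\mathbf M(\zeta)w=0$, and it is then unique. This constructs $E$ and $\Phi$ meromorphically. Since $K_{-\zeta}=K_\zeta$, uniqueness gives both functional equations. ∎

### 3.3 The divisor of $D$

**Proposition 8.** *We have*
$$D(-\zeta)=(-1)^m\varphi(\zeta)D(\zeta),\qquad\operatorname{div}D=\sum_\zeta\nu(\zeta)[\zeta]-\sum_{k\ge1}\operatorname{rk}(Q_0^k)[k].\tag{7}$$
*Each $\Sigma_\theta$ contains only finitely many zeros. Changing $\theta,J,Y,\mu_0$ multiplies $D$ by the exponential of a polynomial in $\mu$ of degree at most $q$.*

*Proof.* The matrix $\mathbf M(\zeta)^{-1}\mathbf M(-\zeta)$ is the identity on $\bigoplus_{j\in J,\,j\ne0}W_j$ and induces $-\Phi(\zeta)$ on the quotient. This proves the first formula.

For the second we use the following result of Gohberg and Sigal [GS]. Let $A(\zeta)$ be a finitely meromorphic Fredholm family, invertible on a punctured disc about $\zeta_0$. The integer $\frac1{2\pi i}\operatorname{tr}\oint A^{-1}dA$ is additive in products. If $A$ is holomorphic, it equals the dimension of the space of polar parts $x$ for which $Ax$ is holomorphic.

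We have
$$\mathbf B=\begin{pmatrix}1&0\\-\tau B^{-1}&1\end{pmatrix}\begin{pmatrix}B&0\\0&\mathbf M\end{pmatrix}\begin{pmatrix}1&-B^{-1}\tau^*U'\\0&1\end{pmatrix}.$$
So the integer attached to $\mathbf B$ is $\operatorname{ord}_{\zeta_0}D$.

Suppose $\zeta_0$ is not a positive integer. Then $v\mapsto(Uv,U'v)$ is holomorphic and injective at $\zeta_0$, so the polar part of $v$ is determined by that of $U(\zeta,y)v$. The gluing in (5) therefore identifies the polar parts annihilated by $\mathbf B$ modulo holomorphic germs with $\mathcal P(\zeta_0)$. Smoothness of the coefficients follows from elliptic regularity. Thus $\operatorname{ord}_{\zeta_0}D=\nu(\zeta_0)$.

At $\zeta_0=k\ge1$, $U_0$ has at most a simple pole, with residue $c\,U_0(-k,y)Q_0^k$ for some $c\ne0$. Write $W_0=\ker Q_0^k\oplus W'$. Let $\Theta$ be multiplication by $\zeta-k$ on $W'$ and the identity on the other summands of $W$. Then $U_0\Theta$ is holomorphic at $k$, where it sends $v+v'$ to
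$$y^{-k}(1+O(y^2))v+c\,y^k(1+O(y^2))Q_0^kv'\qquad(y\to0).$$
The first summand contains only powers of $y$ below $y^k$, so this map is injective. Applying the preceding argument to $U\Theta$ gives $\nu(k)=\operatorname{ord}_k(D\det\Theta)=\operatorname{ord}_kD+\operatorname{rk}Q_0^k$.

The divisor and $\varphi$ are independent of all choices. Hadamard's theorem and the first formula in (7) now give the last assertion. The assertion about sectors follows from the invertibility of $\mathbf B$ in §3.2. ∎

Below, $\mathcal C_\theta$ is the boundary of $\{\zeta\in\Sigma_\theta:|\zeta|\ge R_0\}$, oriented upwards. We take $R_0$ so large that this region contains no resonance and no zero or pole of $D$.

### 3.4 Proof of Theorem 1(b)

Let $U_0(\zeta,y)c(\zeta)$ be the zero mode of $R(\zeta)f$ for large $y$. Apply Green's formula to $R(\zeta)f$ and $E^\vee(\zeta,v^\vee)$. The operator $Q$ for the dual representation is the transpose of $Q$. Hence Wronskians of outgoing modes vanish, while that of $U_0(\zeta)$ and $U_0(-\zeta)$ is $2\zeta$. We obtain
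$$2\zeta\,(c(\zeta),v^\vee)=(f,E^\vee(\zeta,v^\vee)).$$
The section $R(-\zeta)f-E(\zeta,c(-\zeta))$ is outgoing, so it equals $R(\zeta)f$. Therefore
$$2\zeta\big(R(\zeta)-R(-\zeta)\big)f=\sum_a\big(f,E^\vee(-\zeta,v_a^\vee)\big)E(\zeta,v_a).\tag{8}$$

We now use Lidskii's summation method. Take $N=q+1$, and $\theta$ with $2N(\frac\pi2-\theta)<\frac\pi2$. Since $\zeta^2Rf=f-RPf$,
$$\frac1{2\pi i}\int_{\mathcal C_\theta}2\zeta w_\varepsilon Rf\,d\zeta=f-\frac1{\pi i}\int_{\mathcal C_\theta}w_\varepsilon RPf\,\frac{d\zeta}\zeta .$$
By (6), dominated convergence and Cauchy's theorem, the last integral tends to $0$ as $\varepsilon\to0$.

The polar parts of $(\zeta-\zeta_0)^lRf$, $l\geq0$, lie in $\mathcal P(\zeta_0)$. So the pole of $Rf$ at $\zeta_0$ has order at most $\nu(\zeta_0)$. Put $D_1=D\prod_k(\zeta-k)^{\operatorname{rk}Q_0^k}$. Then $D_1$ and $D_1Rf$ are entire of order at most $2q$.

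The minimum modulus theorem for $D_1$ gives circles $|\zeta|=R_k\to\infty$ on which $Rf=O(\exp R_k^{2q+1})$ in $L^2_{\rm loc}$. Between $\mathcal C_\theta$ and the imaginary axis, $|w_\varepsilon|\le\exp(-c\varepsilon|\zeta|^{2N})$ for large $\zeta$. We may therefore move the contour to the imaginary axis along these circles. Symmetrizing under $\zeta\mapsto-\zeta$ and using (8) proves the expansion. ∎

## 4. The geometric side

For even $g\in C_c^\infty(\mathbb R)$ let $k_g$ be the point-pair invariant with Selberg transform $h$. As a function of $|z-z'|^2/(yy')$, it is determined by
$$g(t)=\int_{\mathbb R^n}k_g\big(|x|^2+4\sinh^2\tfrac t2\big)dx.$$
On $\mathbb H$, convolution with $k_g$ is $\int g(t)\cos(t\sqrt P)\,dt$, which also defines it for non-smooth $g$. If $\operatorname{supp}g\subset[-L,L]$, the kernel is supported at distance at most $L$, so it acts on sections for every $\chi$. The map $g\mapsto k_g$ loses only finitely many derivatives.

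On functions $y^{n/2}v(t)e^{i\omega\cdot x}$ with $\omega\cdot\omega=u^2$, this convolution acts on $v$ by the kernel
$$\begin{aligned}\mathsf k_g(t,t';u)&=\int_{\mathbb R^n}k_g\big(|x|^2+4\sinh^2\tfrac{t-t'}2\big)e^{iu\sqrt{yy'}x_1}dx\\&=-\int_{|t-t'|}^\infty g'(\sigma)J_0\Big(u\sqrt{2yy'(\cosh\sigma-\cosh(t-t'))}\Big)d\sigma .\end{aligned}\tag{9}$$
The second equality follows by comparing Taylor coefficients in $u$. The second expression remains valid, and is continuous, for Lipschitz $g$. Differentiating in $\omega$ shows that the kernel on $W_j$ is obtained by substituting $Q_j$ for $u^2$.

Put
$$F_g(u)=\mathsf k_g(0,0;u),\qquad\Psi_g(u)=\int_u^{u+\infty}F_g(x)\frac{dx}x.$$
Then $F_g(0)=g(0)$ and $\mathsf k_g(t,t;u)=F_g(ue^t)$. For smooth $g$, $F_g$ lies in the class $\mathcal E$ of even entire functions that decrease rapidly in every horizontal strip.

The path defining $\Psi_g$ is horizontal. The naive trace over the cusp would integrate along the ray through $\kappa_j$, where $F_g$ can grow exponentially.

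**Proposition 9.** *If $Y=e^T$ is large in terms of $\operatorname{supp}g$, then*
$$\int_{X_Y}\sum_{\gamma\in\Gamma}\operatorname{tr}\chi(\gamma)k_g(z,\gamma z)\,dz+\sum_{j\ne0}d_j\Psi_g(\kappa_jY)+m\Big(\frac{h(0)}4-Tg(0)\Big)=\mathcal G(g).\tag{10}$$
*By continuity this also holds for even $g\in C_c^{2p}$ when $p$ is large.*

*Proof.* **Step 1: Poisson summation.** For $F\in\mathcal E$ let $\check F$ be the inverse Fourier transform of $F(|\cdot|)$ on $\mathbb R^n$. It decays faster than every exponential. Computing the trace of the associated convolution on $S$ in two ways gives
$$\sum_jd_jF(\kappa_jy)=y^{-n}\sum_{\mathfrak a}\sum_{\gamma\in\Gamma_{\mathfrak a}}\operatorname{tr}\chi(\gamma)\int_{S_{\mathfrak a}}\check F\Big(\frac{x-\gamma x}y\Big)dx.\tag{11}$$
The group $\Gamma_{\mathfrak a}$ acts freely, and $\chi$ grows at most exponentially on it. So (11) equals $Cy^{-n}+O(y^\infty)$ as $y\to0$.

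**Step 2: a limit formula.** Let $\Psi(u)=\int_u^{u+\infty}F\,dx/x$ and $\beta(F)=\int_0^\infty F'(x)\log x\,dx$. We claim that, as $\eta\to0$,
$$\sum_{j\ne0}d_j\Psi(\kappa_j\eta)=C'\eta^{-n}+F(0)(m\log\eta-\delta_\chi)+m\beta(F)+o(1).\tag{12}$$
If $F(0)=0$, then $\Psi\in\mathcal E$ and $\Psi(0)=-\beta(F)$, so (12) follows from Step 1 applied to $\Psi$. By linearity it remains to treat $F=e^{-u^2}$, for which $\beta=\gamma_E/2$, with $\gamma_E$ Euler's constant.

Let $\sum^*$ run over the $j\neq0$ with $|\arg\kappa_j|<\pi/4$. Let $m'$ be the total dimension of the finitely many other modes, including $W_0$. By Step 1, $\sum^*d_je^{-\kappa_j^2y^2}=Cy^{-n}-m'+O(y^2)$.

The Mellin transform of this function is $\frac12\Gamma(\frac w2)\xi^*(w)$, where $\xi^*=\sum^*d_j\kappa_j^{-w}$. This continues $\xi^*$, and hence $\xi$, to $w=0$. Comparing Laurent coefficients there gives
$$\sideset{}{^*}\sum d_j\Psi(\kappa_j\eta)=\tfrac Cn\eta^{-n}+m'\log\eta+(\xi^*)'(0)+m'\beta+o(1).$$
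For each omitted $j\neq0$ we have $\Psi(\kappa_j\eta)=-\log\kappa_j-\log\eta-\beta+o(1)$. Adding these terms proves (12).

**Step 3: the constant $\beta(F_g)$.** For $0<w<\frac12$, formula (9) and the Mellin transform of $J_0$ give
$$\int_0^\infty F_g(x)x^{w-1}dx=-\frac{\Gamma(1+w/2)}{w\,\Gamma(1-w/2)}\int_0^\infty g'(t)\big(\sinh\tfrac t2\big)^{-w}dt.$$
The left side is $g(0)/w-\beta(F_g)+O(w)$. Hence
$$\beta(F_g)=\gamma_Eg(0)-\int_0^\infty g'(t)\log\sinh\tfrac t2\,dt.$$
Inserting $\log\sinh\frac t2=\frac t2-\log2-\sum_{k\geq1} e^{-kt}/k$ gives
$$\beta(F_g)=\frac{h(0)}4-g(0)\log2-\frac1{2\pi}\int h(r)\psi(1+ir)\,dr.\tag{13}$$

**Step 4: unfolding.** For large $Y$, if $z$ lies in a horoball above height $Y$ and $k_g(z,\gamma z)\ne0$, then $\gamma$ stabilizes that horoball. So the hyperbolic and elliptic terms in (10) are their full orbital integrals, and only finitely many classes contribute. These have the classical values [H, GW], which are $c_\gamma g(\ell_\gamma)$ and the elliptic part of $\int h\rho$. The identity contributes $k_g(0)\dim V\operatorname{vol}X_Y$.

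Put $C=k_g(0)\dim V\operatorname{vol}S$. By (11), the parabolic terms unfold to
$$\int_0^Y\Big(\sum_jd_jF_g(\kappa_jy)-Cy^{-n}\Big)\frac{dy}y .$$
The integrand vanishes for small $y$. For small $\eta$ the integral therefore equals
$$\sum_{j\ne0}d_j\big(\Psi_g(\kappa_j\eta)-\Psi_g(\kappa_jY)\big)+mg(0)(T-\log\eta)-\tfrac Cn(\eta^{-n}-Y^{-n}).$$
The term $CY^{-n}/n$ completes $\operatorname{vol}X_Y$ to $\operatorname{vol}X$, and Plancherel inversion then gives the rest of $\int h\rho$. Now let $\eta\to0$ and use (12) and (13). The multiples of $\eta^{-n}$ must cancel, because the expression is independent of $\eta$. This proves (10). ∎

## 5. Asymptotics of the determinant

Fix $L>0$, and an even $\vartheta\in C_c^\infty(-L-1,L+1)$ equal to $1$ on $[-L,L]$. Put
$$g_\zeta(t)=\vartheta(t)\frac{e^{-\zeta|t|}}{2\zeta}.$$
Call a holomorphic function of large $\zeta\in\Sigma_\theta$ *negligible* if it is $O(|\zeta|^Ne^{-L\operatorname{Re}\zeta})$ for some $N$. Its derivatives are negligible in every smaller sector. Since $\theta<\pi/2$ is arbitrary, we may differentiate freely.

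**Proposition 10.** *For $p$ large in terms of $n$, the function $\partial^{p+1}\log D-\mathcal G(\partial^pg_\zeta)$ is negligible.*

*Proof.* For $p\ge q$, Proposition 8 shows that $\partial^{p+1}\log D$ is independent of $Y$. We take $Y$ large in terms of $L$.

**Step 1: the resolvent on compact sets.** We have $-g_\zeta''+\mu g_\zeta=\delta_0+e_\zeta$. Here $e_\zeta$ is smooth, supported in $L\le|t|\le L+1$, and negligible with all its derivatives. If $f$ has compact support, then so does $k_{g_\zeta}*f$, which is therefore outgoing. By uniqueness,
$$R(\zeta)f=k_{g_\zeta}*f-R(\zeta)(k_{e_\zeta}*f).\tag{14}$$
The kernel of $k_{e_\zeta}*$ on $X$ is smooth, properly supported, and locally negligible with all derivatives. Apply (6), with a larger cutoff height, and interior elliptic estimates, which lose only powers of $|\zeta|$. It follows that the last operator in (14) has a smooth kernel, negligible with all derivatives on compact sets.

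**Step 2: the modes at height $Y$.** Let $G_j(t,t')$ be the $(j,j)$ block of the kernel of $R$ in the cusps, and put
$$H_j=G_j(T,T)-G_j^0(T,T).$$
We claim that for every $l$ the quantities
$$a_j^lH_j\quad(j\geq0),\qquad a_j^l\big(\Psi^0(\kappa_jY)-\Psi_{g_\zeta}(\kappa_jY)\big)\quad(j\ne0)\tag{15}$$
are negligible uniformly in $j$.

Fourier coefficients of a smooth kernel decrease rapidly. So Step 1 gives such a bound for $G_j(T,T)-F_{g_\zeta}(Y\sqrt{Q_j})$, where the even function $F_{g_\zeta}$ is read as a function of $Q_j$.

Next, $\mathsf k_{g_\zeta}(\cdot,0;u)$ is compactly supported and satisfies
$$\Big(-\frac{d^2}{dt^2}+u^2e^{2t}+\mu\Big)\mathsf k_{g_\zeta}(t,0;u)=\delta_0+\mathsf k_{e_\zeta}(t,0;u).$$
Integrating against $G^0$ gives
$$F_{g_\zeta}(u)-I_\zeta(u)K_\zeta(u)=\int_{|t|\le L+1}G^0(0,t;u)\,\mathsf k_{e_\zeta}(t,0;u)\,dt.$$
By Lemma 7 and the Paley–Wiener estimate for the first integral in (9), the right side is negligible and rapidly decreasing in $u\in\Omega$.

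Choose $\Omega$ to contain discs of a fixed radius about all $\kappa_jY$, $j\ne0$. Horizontal integration gives the second bound in (15).

The matrices $Q_j-\kappa_j^2$ are nilpotent, of bounded size and of norm $O(a_j)$. So Cauchy's estimates allow the substitution $u=Y\sqrt{Q_j}$, at the cost of a fixed power of $a_j$. This gives the first bound for $j\ne0$. For $j=0$, use the same identity with $G_0^0$.

**Step 3: the low modes.** Let $R_{\mathcal H}=(B+\tau^*\Lambda\tau)^{-1}$, the compression of $R$ to $\mathcal H$. Then
$$R_{\mathcal H}=B^{-1}-B^{-1}\tau^*\Lambda(1+M\Lambda)^{-1}\tau B^{-1},\qquad\tau R_{\mathcal H}\tau^*=(1+M\Lambda)^{-1}M .$$
Since $\partial M=-\tau B^{-2}\tau^*$, it follows that
$$\operatorname{Tr}(R_{\mathcal H}-B^{-1})=\partial\log\det(1+M\Lambda)-\operatorname{tr}(\tau R_{\mathcal H}\tau^*\,\partial\Lambda).$$
Also $\mathbf M=(1+M\Lambda)U$ and $\partial^{p+1}\log D_0=\operatorname{Tr}\partial^pB^{-1}$. Writing $\Lambda_j=-U_j'U_j^{-1}$ at $t=T$, we obtain
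$$\partial^{p+1}\log D=\operatorname{Tr}\partial^pR_{\mathcal H}+\sum_{j\in J}\partial^pb_j,\qquad b_j=\partial\log\det U_j+\operatorname{tr}\big(G_j(T,T)\,\partial\Lambda_j\big).$$
By (2) and the formula for $U_0$,
$$b_j=\operatorname{tr}(H_j\,\partial\Lambda_j)+\begin{cases}d_j\Psi^0(\kappa_jY),&j\ne0,\\[2pt] m\big(\frac1{4\zeta^2}-\frac T{2\zeta}\big),&j=0.\end{cases}\tag{16}$$

**Step 4: the high modes.** Let $j\notin J$ and $\hat U(t)=U_j(\zeta,e^t)U_j(\zeta,Y)^{-1}$. Let $G_j^D$ be the Dirichlet Green operator of this mode on $[T,\infty)$. If $w=G_j^Df$ is extended by zero, then
$$(P+\mu)w=f-\delta_T\int_T^\infty\hat Uf\,dt.$$
Apply $R$ and $G_j^0$ to this identity and subtract. For $t,t'\ge T$ we obtain
$$G_j(t,t')=G_j^0(t,t')+\hat U(t)H_j\hat U(t').$$
This block of $R_{\mathcal H}$ is of trace class, by the eigenvalue count for one mode in §3.1. A trace class operator with a continuous kernel has trace equal to its diagonal integral [B]. By (1), the trace of the block is again the right side of (16).

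**Step 5: assembly.** Let $G$ be the kernel of $R$. For large $p$, $\partial^pG$ is continuous by (14), since $\partial^pg_\zeta\in C_c^{2p}$. Summing the traces of the diagonal blocks gives
$$\partial^{p+1}\log D=\int_{X_Y}\operatorname{tr}\partial^pG(z,z)\,dz+\sum_{j\ge0}\partial^pb_j .$$
By (15) and Lemma 7, $\sum_j\operatorname{tr}(H_j\,\partial\Lambda_j)$ is negligible. Moreover $g_\zeta(0)=1/(2\zeta)$, and $\int g_\zeta-\zeta^{-2}$ is negligible. Thus (14)–(16) identify the right side, up to a negligible error, with the left side of (10) for $g=\partial^pg_\zeta$. ∎

## 6. Proofs of Theorems 2 and 3 for general $\chi$

### 6.1 The zeta function

For $\operatorname{Re}\zeta>0$ define
$$\lambda(\zeta)=2\zeta\int_{\mathbb R}\rho(r)\Big(\frac1{r^2+\zeta^2}-\sum_{l<p}\frac{(1-\zeta^2)^l}{(r^2+1)^{l+1}}\Big)dr .$$
Shifting the contour continues $\lambda$ to $\mathbb C$, with
$$\lambda(\zeta)+\lambda(-\zeta)=4\pi\rho(i\zeta).\tag{17}$$
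The function $\lambda$ is holomorphic on $\operatorname{Re}\zeta\ge0$ and polynomially bounded away from its poles. These are simple and lie among the points $-\frac n2-k$, $k\ge0$. We compute the residues from (17).

- For even $n$, $\rho$ is a polynomial and $e(X)=0$.
- For odd $n$, the volume term gives $(-1)^{\frac{n+1}2}\frac{2\operatorname{vol}X}{\operatorname{vol}\mathbb S^{n+1}}\dim V\frac{(2k+n)(k+n-1)!}{k!\,n!}$.
- An elliptic class gives $|\Gamma_\gamma|^{-1}\operatorname{tr}\chi(\gamma)\frac{\sin(2k+1)\theta_\gamma}{\sin\theta_\gamma}$. The last factor is the character of $\operatorname{Sym}^{2k}\mathbb C^2$.

By Gauss–Bonnet and averaging of characters over the stabilizers, the total residue is the integer $-t_k$. So $Z_0(\zeta)=\exp\int_0^\zeta\lambda$ is meromorphic of finite order.

Apart from its hyperbolic sum, $\mathcal G$ is a tempered distribution. In that part, removing the cutoff $\vartheta$ from $\partial^pg_\zeta$ causes a negligible error. We also have
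$$\frac1{2\pi}\int\frac{\psi(1+ir)}{r^2+\zeta^2}dr=\frac{\psi(1+\zeta)}{2\zeta},\qquad\psi(1+\zeta)-\frac1\zeta=\psi(\zeta).$$
Proposition 10 therefore says that
$$\partial^{p+1}\Big[\log\frac{D(\zeta)\Gamma(\zeta)^me^{\zeta(\delta_\chi+m\log2)}}{Z_0(\zeta)}+\sum_{\ell_\gamma\le L}\frac{c_\gamma}{\ell_\gamma}e^{-\zeta\ell_\gamma}\Big]$$
is negligible. Integrate $p+1$ times from $+\infty$. The bracket is then a polynomial $\Pi(\mu)$ plus a negligible function. Comparison on the positive axis shows that $\Pi$ is independent of $L$ and $\theta$. Define
$$Z(\tfrac n2+\zeta,\chi)=e^{-\Pi(\zeta^2)}\,\frac{D(\zeta)\,\Gamma(\zeta)^m\,e^{\zeta(\delta_\chi+m\log2)}}{Z_0(\zeta)}.\tag{18}$$
This function has finite order and satisfies Theorem 3(b). Its divisor and its functional equation follow from (7) and (17). Uniqueness follows from Hadamard's theorem.

### 6.2 The trace formula

We use a standard consequence of Hadamard factorization. On a unit disc centred at $\zeta_1$, the logarithmic derivative of a meromorphic function of finite order is a sum of $O((1+|\zeta_1|)^N)$ terms $\pm(\zeta-\zeta_0)^{-1}$, over nearby zeros and poles, plus $O((1+|\zeta_1|)^N)$.

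On a unit segment of the imaginary axis, each such term is a distribution of order one with uniformly bounded norm. Hence $D'/D$ and $\varphi'/\varphi$ are tempered on that axis. Also $D'/D$ is polynomially bounded on a sequence of circles tending to infinity.

Consider
$$I_\varepsilon=\frac1{2\pi i}\int_{\mathcal C_{\pi/3}}h_\varepsilon(i\zeta)\frac{D'}D(\zeta)\,d\zeta.$$
Between the contour and the imaginary axis, $|h_\varepsilon(i\zeta)|\le Ce^{C|\zeta|-\varepsilon|\zeta|^2/2}$ for large $\zeta$. Move the contour to the axis. By (7), $\frac{D'}D(\zeta)+\frac{D'}D(-\zeta)=-\frac{\varphi'}\varphi(\zeta)$, so
$$I_\varepsilon=\sideset{}{'}\sum_{\operatorname{Re}\zeta\ge0}\nu(\zeta)h_\varepsilon(i\zeta)-\sum_{k\ge1}\operatorname{rk}(Q_0^k)h_\varepsilon(ik)-\frac1{4\pi}\int h_\varepsilon(r)\frac{\varphi'}\varphi(ir)\,dr.$$

It remains to show that $I_\varepsilon\to\mathcal G(g)$. Choose $L$ with $\operatorname{supp}g\subset(-L,L)$. By (18) and Theorem 3(b),
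$$\frac{D'}D=2\zeta\Pi'(\zeta^2)+\lambda(\zeta)-(\delta_\chi+m\log2)+\frac m\zeta-m\psi(1+\zeta)+\sum_{\ell_\gamma\le L}c_\gamma e^{-\zeta\ell_\gamma}+\mathfrak r(\zeta),$$
with $\mathfrak r$ negligible.

The product $h(i\zeta)\mathfrak r(\zeta)$ decays exponentially in $\Sigma_{\pi/3}$, and $e^{\varepsilon\zeta^2}$ is uniformly bounded on the contour for $\varepsilon\le1$. By dominated convergence and Cauchy's theorem, the contribution of $\mathfrak r$ tends to $0$.

For the other terms, move the contour to the imaginary axis and let $\varepsilon\to0$.

- The odd polynomial gives $0$.
- The term $\lambda$ gives $\int h\rho$, by (17).
- The term $m/\zeta$ gives $mh(0)/2$.
- The term $-m\psi(1+\zeta)$ gives the digamma integral.
- The constant and the exponentials give the terms with $g(0)$ and $g(\ell_\gamma)$, by Fourier inversion.

Their sum is $\mathcal G(g)$. ∎

## 7. Non-expanding monodromy

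Assume now that $\chi$ is non-expanding. Then $\kappa_j>0$ for $j\ne0$, and $\chi$ grows polynomially on each $\Gamma_{\mathfrak a}$. Fix a generic $o\in\mathbb H$. As in [DM2, FP1],
$$\|\chi(\gamma)\|\le Ce^{c\,d(o,\gamma o)}.\tag{19}$$
To see this in any dimension, choose uniformly separated horoballs. Cut the geodesic from $o$ to $\gamma o$ into $O(1+d(o,\gamma o))$ pieces, each either of bounded length in the thick part or an excursion into a horoball. An excursion of length $l$ contributes, up to bounded factors, an element of some $\Gamma_{\mathfrak a}$ with Euclidean displacement $O(e^{l/2})$. Its image under $\chi$ has norm $O(e^{cl})$. Multiplying these bounds proves (19).

Every closed geodesic meets the thick part. Hence $\operatorname{tr}\chi(\gamma)=O(e^{c\ell_\gamma})$, and the Euler product converges for large $\operatorname{Re}s$. Its logarithm is $-\sum c_\gamma\ell_\gamma^{-1}e^{-\zeta\ell_\gamma}$.

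**Lemma 11.** *The real parts of the resonances are bounded above.*

*Proof.* Let $\nu(\zeta)>0$ and $\operatorname{Re}\zeta>2m$. The leading coefficient of a non-zero element of $\mathcal P(\zeta)$ is a non-zero $L^2$-eigenfunction $f$.

On the Dirichlet domain about $o$, the bundle metric is comparable to a fixed norm on $V$, and $d(o,\gamma o)\le2d(o,\gamma z)$. Summing over translates and using (19) gives
$$\int_{\mathbb H}|f(z)|_V^2\,e^{-c'd(o,z)}dz<\infty,$$
with $c'$ independent of $\zeta$.

Choose $z_0$ with $f(z_0)\neq0$. The mean of $f$ over the sphere of radius $R$ about $z_0$ is $f(z_0)$ times the spherical function. That function is asymptotic to a non-zero multiple of $e^{(\zeta-n/2)R}$. Hence $2\operatorname{Re}\zeta\le c'$. ∎

**End of the proof of Theorem 2.** The resonances with $\operatorname{Re}\zeta\ge0$ lie in a strip and have a polynomially bounded counting function. Also $h_\varepsilon\to h$ in Schwartz space. So we may set $\varepsilon=0$. ∎

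**Proof of Theorem 3(c).** By Lemma 11 and finite order, $Z'/Z-\sum c_\gamma e^{-\zeta\ell_\gamma}$ is holomorphic and polynomially bounded in a right half-plane. By Theorem 3(b), it decays faster than every exponential on the positive axis. The Phragmén–Lindelöf principle forces it to vanish. Both $Z$ and the Euler product tend to $1$, so they agree. ∎

**Proof of Theorem 1(c).** Let $z$ lie in a compact set, where we put $y_z=1$, or in a Siegel set at height $y_z\geq1$. Choose coset representatives so that the coordinate $x(\gamma z)$ at $\mathfrak a$ is bounded.

Omit the trivial coset if $z$ is in the Siegel set at $\mathfrak a$. For the other cosets $y(\gamma z)$ is bounded, and (19) gives $\|\chi(\gamma)^{-1}\|\ll(y_z/y(\gamma z))^c$. By the standard estimate for scalar Eisenstein series, their sum is
$$\ll y_z^{c}\sum y(\gamma z)^{\operatorname{Re}s-c}\ll y_z^{\,n+2c-\operatorname{Re}s}.$$
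Thus for large $\operatorname{Re}s$ the series converges to an eigenfunction. It differs from $e_v$ at $\mathfrak a$, and from $0$ at the other cusps, by a bounded solution. A bounded solution has no $I_\zeta$-component and no $U_0(-\zeta)$-component, so it is outgoing. Uniqueness in Theorem 1(a) finishes the proof. ∎

## 8. The corollaries and two examples

**Proof of Corollary 4.** Here $m=0$ and $\operatorname{Re}\kappa_j>0$ for all $j\neq 0$. As in §3.2, a generalized eigenfunction is outgoing exactly when it is square integrable.

The family $\mathbf B$ is now entire in $\mu$. The proof of Proposition 8, in the variable $\mu$, shows that $D$ vanishes at $\mu=-r_j^2$ to the order of the algebraic multiplicity. The trace formula is then Theorem 2.

By Hadamard factorization and Proposition 10, as $\mu\to+\infty$,
$$\sum_j(r_j^2+\mu)^{-p-1}\sim\int\rho(r)(r^2+\mu)^{-p-1}dr.$$
By Proposition 8, $\arg r_j^2\to0$. So $(r_j^2+\mu)/(|r_j|^2+\mu)\to1$ as $j\to\infty$, uniformly in $\mu>0$, and we may replace $r_j^2$ by $|r_j|^2$. The Hardy–Littlewood Tauberian theorem for Stieltjes transforms gives the Weyl law. ∎

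**Proof of Corollary 5.** The representations $\chi\otimes\wedge^c\mathrm{St}$ are non-expanding. For hyperbolic $\gamma$ of length $\ell$,
$$\det(1-xm_\gamma)=\frac{\det(1-x\,\mathrm{St}(\gamma))}{(1-xe^{\ell})(1-xe^{-\ell})}=\sum_{a+b+c\le n}(-1)^cx^{a+b+c}e^{(a-b)\ell}\operatorname{tr}\wedge^c\mathrm{St}(\gamma),$$
because the left side has degree $n$ in $x$. Setting $x=e^{-\ell}$ gives
$$1=\sum_{b+c\le n}(-1)^c(n+1-b-c)\frac{e^{-(2b+c)\ell}\operatorname{tr}\wedge^c\mathrm{St}(\gamma)}{\det(1-e^{-\ell}m_\gamma)}.$$
Multiply by $-(\ell^0_\gamma/\ell)\operatorname{tr}\chi(\gamma)e^{-s\ell}$, sum over $[\gamma]$, and apply Theorem 3(c). ∎

This proof needs the case of Jordan blocks even when $\chi$ is unitary.

**The additional poles occur.** Take $\Gamma=PSL_2(\mathbb Z)$ and $\chi=\operatorname{Sym}^2\mathbb C^2$. Then $Z(s,\chi)=Z(s-1)Z(s)Z(s+1)$ in terms of the untwisted function. The untwisted function has a simple pole at $\frac12$, so $Z(s,\chi)$ has a simple pole at $\frac32$. This is the pole given by $\operatorname{rk}Q_0=1$ in Theorem 3.

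**Lemma 11 can fail for expanding twists.** Let $n=1$, and let $\chi:\Gamma\to\mathbb R_{>0}$ satisfy $\chi(\gamma_{\mathfrak a})>1$ for a parabolic $\gamma_{\mathfrak a}$. Suppose the real parts of the resonances were bounded above.

Apply Theorem 2 to $g=g_0(\cdot-L)+g_0(\cdot+L)$, with $g_0\ge0$ even and $g_0(0)>0$. Every term other than the hyperbolic sum is then $O(e^{CL})$. Since all $c_\gamma$ are positive, this gives $\chi(\gamma)=O(e^{C'\ell_\gamma})$. That is false for $\gamma=\gamma_{\mathfrak a}^k\gamma_0$ with $\gamma_0\notin\Gamma_{\mathfrak a}$, whose length is $2\log k+O(1)$.

So for these twists the resonances have arbitrarily large real part, although every sector $\Sigma_\theta$ contains only finitely many of them.
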